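\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[hidelinks]{hyperref}

\newcommand{\coeff}{\mathsf e}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tHom}{\widetilde{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Weil}{\mathrm{Weil}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gys}{\operatorname{gys}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cre}{\operatorname{cre}}
\newcommand{\Cas}{\mathrm{Cas}}
\newcommand{\cG}{\check G}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
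\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\sS}{\mathscr S}
\newcommand{\Hk}{\mathsf H}
\newcommand{\hh}{\mathsf h}
\newcommand{\fd}{\mathsf d}
\newcommand{\ft}{\mathsf t}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newtheoremstyle{void}{}{}{}{}{\bfseries}{.}{ }
  {\thmname{#1}\thmnumber{#2}\thmnote{ {\mdseries\textit{#3}}}}
\theoremstyle{void}
\newtheorem{void}[subsubsection]{}

\title[Arthur parameters of genuine cusp forms]{Arthur parameters of genuine cusp forms and their centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $L$-parameter of a genuine cusp form over a global function field comes from an Arthur parameter whose connected centralizer is semisimple modulo the center. The group is split, while the cover, the level and the characteristic are arbitrary. In particular, the Arthur parameter is elliptic as soon as one Satake parameter is regular.
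\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Building on the work of V.~Lafforgue \cite{VLaf}, Zhao \cite{Zha} decomposed the genuine cusp forms on a covering group over a global function field according to semisimple $L$-parameters. His theorem does not say which semisimple parameters can occur.

For reductive groups, Lafforgue conjectured that only those coming from elliptic Arthur parameters do (\emph{cf.}~\cite{Art}, \cite[Conjecture 12.7]{VLaf}). This article treats the conjecture for covers of split groups, with arbitrary ramification. We construct the Arthur parameter and show that its connected centralizer has no central torus. This proves the conjecture for all cusp forms with a regular Satake parameter. For ramified forms, these statements on the centralizer appear to be new even for the trivial cover.

\subsection{Arthur parameters}

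\begin{void}\label{void-context}
Let $X$ be a smooth, proper, geometrically connected curve over $\mathbf F_q$. Fix a nonempty finite closed subscheme $D\subset X$, with complement $U$. Put $\coeff:=\overline{\mathbf Q}_\ell$ for a prime $\ell\nmid q$, and fix $q^{1/2}\in\coeff$.

Let $G$ be a split reductive group and $\mu$ an \'etale level of $G$ over $U$, in the sense of \cite{Zha}. The trivial cover and the Brylinski--Deligne covers arise in this way. Write $H$ for the metaplectic dual group and ${}^LH$ for the $L$-group, an extension of $\pi_1(U)$ by $H(\coeff)$. By \cite[Theorem 8.1.6]{Zha}, the excursion operators decompose the space of genuine cusp forms of level $D$ invariant under a central lattice $\Xi$:
\begin{equation}\label{eq-decomposition}
\mathrm{Fun}_{\mathrm{cusp},\zeta}(\widetilde{\Bun}_{G,D}/\Xi,\coeff)\simeq\bigoplus_{[\sigma]}\mathbf H_{D,[\sigma]}.
\end{equation}
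The sum runs over classes of semisimple continuous sections $\sigma:\pi_1(U)\to{}^LH$.
\end{void}

\begin{void}
Denote by $\cG$ the \emph{adjoint} group of $H$. Since $G$ is split, a section $\sigma$ induces a homomorphism $\sigma_{\ad}:\pi_1(U)\to\cG(\coeff)$. For $w\in\pi_1(U)$, put $d_w:=\mathrm{diag}(q^{\deg w/2},q^{-\deg w/2})\in\SL_2(\coeff)$, where a geometric Frobenius of $\mathbf F_q$ has degree $1$.

An \emph{Arthur parameter} for $\sigma$ consists of a semisimple $L$-parameter $\sigma_0$ and a homomorphism $\phi:\SL_2\to H$ with commuting images, such that $\sigma_{0,\ad}$ is pure of weight $0$ and
$$
\sigma(w)=\sigma_0(w)\,\phi(d_w).
$$
Its \emph{centralizer} $S\subset\cG$ is the subgroup commuting with $\sigma_{0,\ad}$ and $\phi$. This is a reductive group. The Arthur parameter is \emph{elliptic} if $S$ is finite.
\end{void}

\begin{thmx}\label{thmx-arthur}
Every $\sigma$ with $\mathbf H_{D,[\sigma]}\neq0$ admits an Arthur parameter for which $S^\circ$ is semisimple. This Arthur parameter is elliptic under either of the following assumptions:
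\begin{enumerate}
\item the semisimple part of $\sigma_{\ad}(w)$ is regular for some $w\in\pi_1(U)$, for example for the Frobenius element at one closed point of $U$;
\item for some faithful representation $V$ of $\cG$, the Hecke-finite degree-$0$ cohomology of Shtukas with coefficients in $V\boxtimes V^\vee$ is a semisimple representation of $\pi_1(U)^2$.
\end{enumerate}
\end{thmx}

\begin{void}
The theorem contains the Arthur--Ramanujan estimate at every point of $U$. Its main content is the assertion on $S$. For instance, a cusp form with a regular Satake parameter cannot have an Arthur parameter which factors through a proper Levi subgroup of ${}^LH$.

For the trivial cover and everywhere unramified forms, Gaitsgory, Lafforgue and Raskin proved the whole conjecture, using the geometric Langlands equivalence (\emph{cf.}~\cite{GLR2}). For split semisimple groups and arbitrary level, the preprints \cite{OA1,OA2} construct Arthur parameters but make no claim of ellipticity. Our proof uses none of these works.
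\end{void}

\begin{void}[What is not proved]
Theorem \ref{thmx-arthur} falls short of the full conjecture: when neither (1) nor (2) holds, we do not exclude that $S^\circ$ is a nontrivial semisimple group. Our argument produces a unipotent element $u\in S$ whose centralizer in $S$ contains no nontrivial torus. The conjecture amounts to $u=1$. The element $u$ measures a failure of semisimplicity of the partial Frobenius operators, which is why (2) suffices.
\end{void}

\subsection{Inner action of the centralizer}

\begin{void}
The idea of the proof is visible for $G=\mathbb G_m$. Multiplication by the degree of a line bundle is a locally finite operator $\partial$ on compactly supported automorphic functions. It satisfies $[\partial,T]=T$ for a Hecke operator $T$ of degree $1$, so $T$ has no eigenvector.

For a general group, we construct such an operator in each direction of the centralizer of a parameter. It comes from the Chern class of the determinant line bundle, integrated along the curve. The construction takes place on perverse sheaves.
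\end{void}

\begin{void}
By the hard Lefschetz theorem, each simple perverse sheaf on $\Bun_{G,D}$ determines a nilpotent orbit $O$ of $\cG$. The Hecke-lisse sheaves with a given orbit form a semisimple category, on which $\Rep(\cG)$ acts by truncated Hecke functors. It splits into blocks indexed by geometric Arthur parameters $\psi$. On such a block the action factors through $\Rep(Z_\psi)$, where $Z_\psi\subset\cG$ is the centralizer of $\psi$.
\end{void}

\begin{thmx}\label{thmx-inner}
The Lie algebra of $Z_\psi$ acts by inner derivations on the de-equivariantization of the block of $\psi$.
\end{thmx}

\begin{void}[The trouble with ramification]
The precise form of Theorem \ref{thmx-inner} is Theorem \ref{thm-inner}. One cannot integrate a Chern class over the open curve $U$, and extending the Hecke correspondence across $D$ creates summands supported over $D$, about which little is known. These summands satisfy the hard Lefschetz theorem with a center of symmetry shifted by one. This is enough to split them off canonically.
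\end{void}

\begin{void}
To return to functions, we regard a cusp form as a class in the trace of Frobenius on the diagonal kernel over $\Bun_{G,D}\times\Bun_{G,D}$. In \S\ref{sec-kernels}, we show that this class is detected by Hecke-lisse kernels, and that finitely many of them suffice. In \S\ref{sec-proof}, Theorem \ref{thmx-inner} turns the class into a section of a D-module on the variety of Weil structures on $\psi$. The finiteness statement bounds the characteristic variety of this D-module, and Theorem \ref{thmx-arthur} follows.
\end{void}

\subsection{Convention}

\begin{void}
Stacks and sheaves are taken over $k:=\overline{\mathbf F}_q$ unless a finite field is mentioned. Tate twists are omitted where Frobenius plays no role. We fix $y\in U(k)$, and write $\pi:=\pi_1(U_k,y)\subset\Weil$ for the geometric fundamental group and the Weil group of $U$.
\end{void}

\begin{void}[Weights]\label{void-weights}
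Twisted sheaves are sheaves on the total space of a gerbe, so the theory of weights on algebraic stacks with affine stabilizers applies to them. We use the following results (\emph{cf.}~\cite{BBD,Del68,Del80,Sun}).
\begin{enumerate}
\item Tensor products, $*$-pullbacks and $!$-pushforwards preserve complexes of weights $\le0$. If $\sK$ has weights $\le0$ and $\sG$ has weights $\ge0$, then $\Ext^j(\sK,\sG)$ has weights $\ge j$.
\item Intermediate extension preserves purity. Pure perverse sheaves, and pure lisse sheaves on smooth schemes, are geometrically semisimple.
\item The direct image of a pure perverse sheaf along a projective morphism is pure and satisfies the relative hard Lefschetz theorem. Hence it is the sum of its shifted perverse cohomology sheaves, already over the finite field.
\end{enumerate}
We also use the theorem of L.~Lafforgue that an irreducible lisse sheaf on a curve over a finite field, with determinant of finite order, is pure of weight $0$ (\emph{cf.}~\cite[Th\'eor\`eme VII.6]{LLaf}).
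\end{void}

\section{Hecke functors}\label{sec-hecke}

In this section, we recall the Hecke functors attached to $\cG$ and compute how the determinant line bundle interacts with fusion (\emph{cf.}~Lemma \ref{lem-casimir}).

\subsection{Recollections}

\begin{void}\label{void-satake}
Let us restrict the twisted geometric Satake equivalence to representations on which the center of $H$ acts trivially (\emph{cf.}~\cite[Theorem 2.3.2, \S1.4, \S3.3]{Zha}). For each finite set $I$, we obtain a symmetric monoidal functor $W\mapsto\sS_W$ from $\Rep(\cG^I)$ to twisted sheaves on the local Hecke stack which are perverse and universally locally acyclic (ULA) over $U^I$. It has the following properties.
\begin{enumerate}
\item It is compatible with restriction to diagonals, and $\sS_{V\boxtimes W}$ is the convolution of $\sS_V$ and $\sS_W$ taken in either order.
\item Over a geometric point of $U$ it is fully faithful. It sends the irreducible representation $V_\lambda$ to the intersection complex of the Schubert variety of $\lambda$, normalized to have weight $0$.
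\end{enumerate}
Here the weights of $\cG$ form a sublattice of finite index in the coroot lattice of $G$.
\end{void}

\begin{void}
Put $B:=\Bun_{G,D}$. It carries a gerbe $\mathcal G_B$, and the twisting gerbe on the global Hecke stack of modifications $P^0\sim P^1$ is $p_1^*\mathcal G_B-p_0^*\mathcal G_B$ (\emph{cf.}~\cite[\S7.1]{Zha}). Complexes on $B$ will be twisted by $-\mathcal G_B$. Then $\sS_W\otimes p_1^*\sF$ is twisted by a gerbe pulled back along $p_0$, and we denote by $\Hk_W\sF$ its direct image on $B\times U^I$.

Locally in the smooth topology, $p_1$ is a product. Thus $\sS_W\otimes p_1^*\sF[|I|]$ is pure and perverse if $\sF$ is, and $\Hk_W\sF$ is ULA over $U^I$. We have $\Hk_V\Hk_W\simeq\Hk_{V\boxtimes W}\simeq\Hk_W\Hk_V$. For $V\in\Rep(\cG)$, write $V*\sF$ for the fiber of $\Hk_V\sF$ at $y$. This is an action of $\Rep(\cG)$.
\end{void}

\subsection{The determinant line bundle}

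\begin{void}
Fix a faithful representation of $G$. The relative determinant defines a line bundle on the Hecke stack which is multiplicative under composition of modifications. We normalize it to be ample relative to $p_0$, and denote its first Chern class by $\kappa$.

Consider $\sS_{V\boxtimes W}$ over $U\times\{y\}$. It is the direct image of a sheaf on each of the two convolution diagrams
\begin{equation}\label{eq-two-orders}
P^0\overset{y}{\sim}P'\overset{x}{\sim}P^1,\qquad P^0\overset{x}{\sim}P''\overset{y}{\sim}P^1.
\end{equation}
The class $\kappa$ of the modification \emph{at $x$} thus defines two endomorphisms $\kappa'$, $\kappa''$ of degree $2$. The diagrams, with their line bundles, are identified over $x\neq y$. Hence $\kappa''-\kappa'$ lifts canonically to a class with support in the fiber over $y$. Write $\res$ and $\gys$ for the restriction to this fiber and for the Gysin map.
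\end{void}

\begin{lem}\label{lem-casimir}
There is an invariant tensor $\Omega\in\cg\otimes\cg$ such that, for all $V$ and $W$,
$$
\kappa''-\kappa'=\gys\circ\,\Omega\circ\res
$$
as classes with support. The tensor $\Omega$ is symmetric and nondegenerate, and the inverse quadratic form on $\cg$ does not vanish on any nonzero cocharacter.
\end{lem}

\begin{proof}
By local acyclicity, the classes of degree $2$ with support form the space of endomorphisms of the fiber, which is $\End_{\cG}(V\otimes W)$. Let $\Omega_{V,W}$ be the element defined by $\kappa''-\kappa'$. It is natural in $V$ and $W$.

Moving the modification at $x$ past two modifications at $y$, one at a time, gives $\Omega_{V,W\otimes W'}=\Omega_{V,W}+\Omega_{V,W'}$. Moving two modifications at $x$ past one at $y$ gives the same identity in the first variable, by multiplicativity of the line bundle. By Tannaka duality, $\Omega_{V,W}$ is the action of an element $\Omega\in(\cg\otimes\cg)^{\cG}$.

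Such an element is a linear combination of the Casimir tensors of the simple factors. It acts on $V_{\lambda+\lambda'}\subset V_\lambda\otimes V_{\lambda'}$ by the scalar $(\lambda\otimes\lambda')(\Omega)$. To compute this scalar, restrict to the section $x\mapsto(\mathscr O\sim\mathscr O(\lambda x+\lambda'y))$, near which both convolution maps are isomorphisms. For integers $a,b$, the natural identification of $\det(\mathscr O(ax):\mathscr O)$ with $\det(\mathscr O(ax+by):\mathscr O(by))$ has order $ab$ at $x=y$. Therefore, up to a sign independent of $\lambda$ and $\lambda'$, the scalar is $\sum_\chi\langle\chi,\lambda\rangle\langle\chi,\lambda'\rangle$, where $\chi$ runs over the weights of the faithful representation. This form is rational and definite.
\end{proof}

\subsection{De-equivariantization}

\begin{void}\label{void-deequiv}
Let $\mathsf A$ be an $\coeff$-linear category with an action $*$ of $\Rep(\cG)$. Its \emph{de-equivariantization} $\widetilde{\mathsf A}$ has the same objects, and morphism spaces
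$$
\tHom(\sF,\sG):=\bigoplus_{V\text{ irreducible}}\Hom(\sF,V*\sG)\otimes V^\vee.
$$
The group $\cG$ acts on them, and $\Hom(\sF,V*\sG)=(V\otimes\tHom(\sF,\sG))^{\cG}$. In $\widetilde{\mathsf A}$, the object $V*\sF$ is the tensor product of $\sF$ with the vector space $V$. The same formula extends any linear functor $\ft$ from $\mathsf A$ to vector spaces to a $\cG$-equivariant functor $\widetilde\ft$ on $\widetilde{\mathsf A}$. For categories of complexes, we include morphisms of all degrees in $\tHom$.
\end{void}

\begin{void}\label{void-symmetric}
Let $\theta^{\sF}$ be an endomorphism of $V*\sF$, natural in $\sF$. On $V*W*\sF\simeq W*V*\sF$, it gives an \emph{outer} operator $\theta^{W*\sF}$ and an \emph{inner} operator $W*\theta^{\sF}$. We call $\theta$ \emph{symmetric} if they agree for all $W$.

View $\theta^{\sF}$ as a matrix with entries in $\tHom(\sF,\sF)$. Suppose that the outer operator minus the inner one is the action of $\sum_i m_i\otimes\xi_i\in\End(V)\otimes\cg$. Naturality with respect to morphisms $\sF\to W*\sG$ then reads
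\begin{equation}\label{eq-commutator}
\theta^{\sG}\alpha-\alpha\,\theta^{\sF}=\sum_i m_i\otimes(\xi_i\cdot\alpha),\qquad\alpha\in\tHom(\sF,\sG).
\end{equation}
In particular, the entries of a symmetric $\theta$ are central in $\widetilde{\mathsf A}$.
\end{void}

\begin{void}\label{void-N}
The class $\kappa$ acts on $V*\sF$. It is symmetric by Lemma \ref{lem-casimir}, because $\res\circ\gys=0$. Its action on $(V\otimes W)*\sF$ is the sum of the actions on the two factors. It is therefore given by an invariant element
$$
N\in\cg\otimes\tHom(\sF,\sF)
$$
of degree $2$, with central coordinates. Thus the graded ring $R:=\mathscr O(\cg)$ acts centrally on $\tHom$.

Let $\mathfrak a\subset R$ be a homogeneous $\cG$-stable ideal. A finite-dimensional graded subrepresentation generating it defines a natural transformation
\begin{equation}\label{eq-eta-ideal}
\eta_{\mathfrak a}:\sF\to K_{\mathfrak a}\sF:=\bigoplus_i W_i*\sF[2i](i),
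\end{equation}
which commutes with the action of $\Rep(\cG)$. A morphism out of $\sF$ lies in $\mathfrak a\cdot\tHom$ if and only if it factors through $\eta_{\mathfrak a}$.
\end{void}

\section{The Lefschetz $\SL_2$}\label{sec-sl2}

The goal of this section is to construct the truncated Hecke action on perverse sheaves with a given nilpotent orbit, together with its geometric Arthur parameter.

\subsection{Nilpotent orbits}\label{sec-orbits}

\begin{void}
Call a perverse sheaf \emph{admissible} if it is a locally finite direct sum of simple perverse sheaves, each having a pure model over a finite field. Denote by $\mathsf P$ the category of finite direct sums of shifts of admissible perverse sheaves on $B$. By \S\ref{void-weights}, it is stable under the action of $\Rep(\cG)$. A morphism in $\mathsf P$ is split injective if and only if it is injective on perverse cohomology.
\end{void}

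\begin{lem}\label{lem-orbit}
For each simple perverse $\sF\in\mathsf P$, there is a nilpotent orbit $O(\sF)\subset\cg$ with the following property: $\eta_{\mathfrak a}$ is split injective on $\sF$ if and only if $\mathfrak a$ does not vanish on $O(\sF)$.
\end{lem}

\begin{proof}
Put $A:=\tHom(\sF,\sF)$, so that $\eta_{\mathfrak a}$ splits if and only if $\mathfrak aA=A$. The invariants of $A$ vanish in negative degrees and equal $\coeff$ in degree $0$. Hence the homogeneous stable ideals with $\mathfrak aA\neq A$ are closed under sums, and there is a largest one. It contains the invariant polynomials of positive degree. The ideals with $\mathfrak aA=A$ are closed under products and $\cG\times\mathbb G_m$ is connected, so this largest ideal is prime. It is therefore the ideal of a nilpotent orbit closure.
\end{proof}

\begin{void}\label{void-quotient}
Fix a nilpotent orbit $O$. Let $\mathfrak p$ be the ideal of $\overline O$, and $\mathfrak q$ the ideal of the union of the orbits $O'\not\geq O$. Denote by $\mathsf P_{\geq O}\subset\mathsf P$ the full subcategory on which $\eta_{\mathfrak q}$ splits. It consists of the complexes whose simple constituents have orbits $\geq O$, and it is stable under $\Rep(\cG)$.

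Let $\mathsf P_O$ be the quotient of $\mathsf P_{\geq O}$ by the morphisms in $\mathfrak p\cdot\tHom$. Complexes whose constituents have orbits $>O$ become zero in $\mathsf P_O$. For $\sK\in\mathsf P$, let $\hh^j(\sK)$ be the sum of the constituents of ${}^pH^j(\sK)$ with orbit $O$, and put $\hh:=\bigoplus_j\hh^j$. Since $\hh(\eta_{\mathfrak p})=0$, the functor $\hh$ is defined on $\mathsf P_O$.
\end{void}

\begin{lem}\label{lem-lowering}
For $\sF\in\mathsf P_{\geq O}$, there is an invariant element $N^-\in\cg\otimes\tHom(\sF,\sF)$ of degree $-2$ such that $N^0:=[N,N^-]$ satisfies $[N^0,N]\equiv2N$ modulo $\mathfrak p$.
\end{lem}

\begin{proof}
Let $Q$ be the cokernel of $(\ad N)^2$ on $\cg\otimes R/\mathfrak p$, where $N$ is the tautological element. Over $O$ it is a vector bundle, in which the class of $N$ vanishes by the Jacobson--Morozov theorem. This class is thus killed by a power of $\mathfrak q$. Since $\mathfrak q$ generates the unit ideal of $A:=\tHom(\sF,\sF)$, the class vanishes in $Q\otimes_RA$. This gives a solution $N^-$, and we take its invariant component of degree $-2$.
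\end{proof}

\begin{rem}\label{rem-other-stacks}
So far, only modifications at $y$ have been used. The results of \S\ref{void-N} and \S\ref{sec-orbits} therefore hold for any stack of $G$-bundles equipped with additional data away from $y$.
\end{rem}

\subsection{Truncated Hecke functors}

\begin{lem}\label{lem-splitting}
For perverse $\sF\in\mathsf P_{\geq O}$, there is a unique isomorphism in $\mathsf P_O$
\begin{equation}\label{eq-splitting}
V*\sF\simeq\bigoplus_j\hh^j(V*\sF)[-j]
\end{equation}
which induces the identity on $\hh$, and under which the only components of $\kappa$ are the maps $\hh^j\to\hh^{j+2}$. The element $N^0$ acts by $j$ on the $j$th summand.
\end{lem}

\begin{proof}
By hard Lefschetz, $N$ and the degree operator are part of an $\mathfrak{sl}_2$-triple acting on $\hh(V*\sF)$. The difference between $N^0$ and the degree operator has degree $0$, and lies in both the kernel and the image of $\ad N$. It therefore vanishes. In any decomposition of $V*\sF$, the endomorphism $N^0$ is thus triangular, with the distinct scalars $j$ on the diagonal. Diagonalizing it gives \eqref{eq-splitting}.

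The grading operators of two such decompositions differ by an endomorphism which commutes with $N$ and strictly lowers $j$. It is zero, because the kernel of $\ad N$ has non-negative weights.
\end{proof}

\begin{void}\label{void-truncated}
Let $\mathsf C_O$ be the semisimple category of admissible perverse sheaves all of whose constituents have orbit $O$. For $\sF\in\mathsf C_O$, put $V\circ\sF:=\hh(V*\sF)$, with its Lefschetz action of $\SL_2$.

Applying \eqref{eq-splitting} twice gives a decomposition of $V*W*\sF$ with commuting outer and inner $\SL_2$-actions. By uniqueness, it is the decomposition \eqref{eq-splitting} for $V\otimes W$. Hence $\circ$ is an action of $\Rep(\cG)$ on $\mathsf C_O$, the functor from graded objects of $\mathsf C_O$ to $\mathsf P_O$ intertwines $\circ$ with $*$, and the $\SL_2$-action is compatible with tensor products.

This $\SL_2$-action is symmetric. Indeed, it is determined by $N$ and the grading, and $N$ is symmetric. The outer grading is the total grading minus the inner one. By Lemma \ref{lem-splitting}, this is the action on $V$ of the element $N^0$ attached to $\sF$, as required.
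\end{void}

\begin{void}\label{void-filtration}
For $\sK\in\mathsf P_{\geq O}$, let $F^\bullet$ be the decreasing monodromy filtration of the nilpotent operator $N$ on $\hh(W*\sK)$. There is an isomorphism, functorial in $\sK$,
\begin{equation}\label{eq-graded}
\gr_F\hh(W*\sK)\simeq W\circ\hh(\sK).
\end{equation}
Indeed, a decomposition of $\sK$ identifies $\hh(W*\sK)$ with $W\circ\hh(\sK)$, and $F^m$ with the sum of the $\SL_2$-weights $\geq m$. A morphism $\sF\to\sF'[i]$ between shifted perverse sheaves raises these weights by $i$, so it acts by zero on $\gr_F$ when $i>0$.
\end{void}

\subsection{Lisse sheaves}

\begin{void}\label{void-lisse}
Fix a continuous homomorphism $\pi\to\Gamma(\coeff)$ with Zariski dense image, where $\Gamma$ is an algebraic group with semisimple identity component. We regard representations of $\Gamma$ as local systems on $U$.

Call $\sF\in\mathsf P$ \emph{lisse} if every $\Hk_V\sF$ is a finite direct sum of complexes $\sG\boxtimes L$, with $\sG\in\mathsf P$ and $L\in\Rep(\Gamma)$. This property passes to summands and to $W*\sF$. Such a decomposition makes $\Gamma$ act on $V*\sF$. Any morphism between complexes of this form, of any degree, restricts at $y$ to an equivariant one. Thus the action is independent of the decomposition, is natural, and commutes with $\kappa$. The same observation over $U^2$ shows that it is symmetric and compatible with tensor products.
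\end{void}

\begin{void}\label{void-blocks}
Let $\mathsf C\subset\mathsf C_O$ be a full subcategory of lisse objects, stable under summands and under $\circ$. Put $\Pi:=\Gamma\times\SL_2$. This group acts on $V\circ\sF$ for $\sF\in\mathsf C$. By \S\ref{void-symmetric}, these actions make $\widetilde{\mathsf C}$ linear over the coordinate ring of the scheme $\Hom(\Pi,\cG)$.

Since $\Pi^\circ$ is semisimple, this scheme is smooth and is a finite disjoint union of $\cG$-orbits (\emph{cf.}~\cite{Bri}). For a point $\psi$, write $Z_\psi$ for its stabilizer, which is reductive, and $\widetilde{\mathsf C}_\psi$ for the fiber of $\widetilde{\mathsf C}$ at $\psi$. Equivariant modules over an orbit are determined by their fibers. Hence $\mathsf C$ is a product of \emph{blocks} indexed by the orbits, and the block of $\psi$ is recovered from $\widetilde{\mathsf C}_\psi$ by taking $Z_\psi$-invariant morphisms.
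\end{void}

\section{The inner action}\label{sec-inner}

We keep the context of \S\ref{void-blocks}. In this section, we prove Theorem \ref{thmx-inner}. We argue with elements of objects of $\mathsf C_O$, meaning elements of their finite-dimensional multiplicity spaces.

\subsection{The operator $\partial_V$}

\begin{void}
Fix $V\in\Rep(\cG)$. Let $Y$ be the stack classifying $P^0\in B$, a point $x$ of the \emph{complete} curve $X$, and a modification $P^0\overset{x}{\sim}P^1$ bounded by the weights of $V$. No level structure is imposed on $P^1$. The map $Y\to B\times X$ is projective, and $\kappa$ is relatively ample.

Over $x\in U$, the bundle $P^1$ inherits a level structure. For an admissible perverse sheaf $\sF$, let $\sM(\sF)$ be the intermediate extension of $\sS_V\otimes p_1^*\sF[1]$ to $Y$. This makes sense because the twisting gerbe is pulled back along $p_0$. Write $E(\sF)\in\mathsf P$ for the direct image of $\sM(\sF)$ on $B$.
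\end{void}

\begin{void}\label{void-three-steps}
Let $\sF\in\mathsf C$ and $M:=\hh(E(\sF))$. The class $\kappa$ acts on $M$, and commutes with the maps of degree $1$
$$
V\circ\sF\xrightarrow{\gys}M\xrightarrow{\res}V\circ\sF.
$$
Since $\sF$ is lisse, the direct image of $\sM(\sF)$ on $B\times X$ is a sum of shifts of perverse sheaves $\sG\boxtimes j_*L[1]$, where $j:U\to X$, and of perverse sheaves supported over $D$.

Put $T:=(V\circ\sF)^\Gamma$. The groups $H^0(X,j_*L)$ show that $\res$ has image $T$. The groups $H^2(X,j_*L)$ show that $\gys$ factors through the projection onto $T$, on which it is injective. The subquotient
$$
M^{\mathrm{mid}}:=\ker(\res)/\im(\gys)
$$
collects the groups $H^1(X,j_*L)$ and the summands over $D$. Its part of degree $i$ comes from the $i$th perverse cohomology sheaf on $B\times X$. By hard Lefschetz for $Y\to B\times X$, the operator $\kappa^i$ maps the part of degree $-i$ of $M^{\mathrm{mid}}$ isomorphically onto the part of degree $i$.

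Denote by $\pr$ the projection of $V\circ\sF$ onto its $\Pi$-invariants.
\end{void}

\begin{lem}\label{lem-partial}
There is a unique endomorphism $\partial_V^{\sF}$ of $(V\circ\sF)^\Pi$ with the following properties, and it is natural in $\sF$.
\begin{enumerate}
\item Every $a\in T$ with $\kappa a=0$ is of the form $\res(s)$, with $\kappa s\in\im(\gys)$.
\item If $\kappa s=\gys(b)$ with $b\in T$, then $b\equiv\partial_V^{\sF}(\pr\res s)$ modulo $\kappa T$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may assume that $a$ is homogeneous, necessarily of degree $i\geq0$. Choose a lift $s$ of degree $i-1$. Then $\kappa s\in\ker(\res)$ has degree $i+1\geq1$. In this degree $\kappa$ is surjective on $M^{\mathrm{mid}}$, so $s$ can be corrected as required.

Suppose next that $\kappa s=\gys(b)$, with $b$ of degree $i$. Note that $\kappa\res(s)=0$. If $i>0$, then $b\in\kappa T$. If $i\leq0$ and $\res(s)=0$, then $s\in\im(\gys)$, since $\kappa$ is injective on $M^{\mathrm{mid}}$ in negative degrees. Again $b\in\kappa T$. For $i<0$, the condition $\res(s)=0$ is automatic. For $i=0$, we obtain a well-defined map $\res(s)\mapsto b$ from the kernel to the cokernel of $\kappa$ on $T$ in degree $0$. Both are identified with $(V\circ\sF)^\Pi$, and this map is $\partial_V^{\sF}$.
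\end{proof}

\subsection{The Leibniz rule}

\begin{prop}\label{prop-leibniz}
Let $\sF\in\mathsf C$ and $W\in\Rep(\cG)$. Let $\Pi$ act on $V\circ W\circ\sF\simeq W\circ V\circ\sF$ through the factor $V$. On the $\Pi$-invariants, we have
$$
\partial_V^{W\circ\sF}=W\circ\partial_V^{\sF}+\pr\Omega.
$$
\end{prop}

\begin{proof}
Put $M':=\hh(W*E(\sF))$. Applying $W*(-)$ to $\kappa$, $\res$, $\gys$, we obtain an operator $\kappa'$ on $M'$ and maps which we still call $\res$ and $\gys$.

\emph{Step 1: the other order of modifications.} Extend the diagrams \eqref{eq-two-orders} over $x\in X$ as above, and take intermediate extensions of the sheaves on them. Both diagrams map to the stack of modifications at $x$ and $y$, isomorphically near $D$. The two intermediate extensions therefore have the same direct image there. On it, $\kappa''=\kappa'+\gys\circ\,\Omega\circ\res$ by Lemma \ref{lem-casimir}, since an identity of classes with support over $y$ can be checked over $U$.

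From the first diagram, the direct image on $B$ is $W*E(\sF)$. The second diagram maps to $Y$. The direct image on $Y$ is the sum of the complexes $\sM({}^pH^j(W*\sF))[-j]$ and of a complex supported over $D$, and $\kappa''$ acts on it as cup product with $\kappa$. Thus $(M',\kappa'')$ is the sum of shifts of the modules of \S\ref{void-three-steps} for the sheaves $\hh^j(W*\sF)$, and of a summand unrelated to $\res$ and $\gys$.

Over $y$, this decomposition may differ from the canonical one by an automorphism $1+\nu$ of $V\circ W\circ\sF$. Here $\nu$ lowers $j$. For the actions through $V$, it therefore raises $\SL_2$-weights, and it commutes with $\Gamma$ and $\kappa$. Hence $(1+\nu)^{\pm1}$ preserves the kernel and the image of $\kappa$, and does not change $\pr$ on the kernel. Lemma \ref{lem-partial} now gives, for every $\Pi$-invariant element $a$:
\begin{enumerate}
\item[(i)] there is a lift $s_1\in M'$ of $a$ with $\kappa's_1\in\im(\gys)$;
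\item[(ii)] if $\res(s)=a$ and $\kappa's=\gys(b)$, then $\partial_V^{W\circ\sF}a=\pr(b)+\pr(\Omega a)$.
\end{enumerate}

\emph{Step 2: strictness.} Let $Y^\circ\subset Y$ be the locus $x\neq y$, and let $E_!$, $E_*$ be the $!$- and $*$-direct images of $\sM(\sF)|_{Y^\circ}$ on $B$. They belong to $\mathsf P$, by the description in \S\ref{void-three-steps}. Hecke functors at $y$ act on $Y^\circ$ by modifying $P^0$ and $P^1$ together. They commute with $\sS_V\otimes p_1^*(-)$, with both direct images, and with $\kappa$.

Since $\eta_{\mathfrak q}$ splits on $\sF$, it splits on $\sM(\sF)$ over $U\setminus\{y\}$. It then splits over $Y^\circ$, because $\sM(\sF)$ has no subobject supported over $D$. In particular $E_!$, $E_*$, and hence $E(\sF)$, lie in $\mathsf P_{\geq O}$.

Equip $M'$ and $W\circ V\circ\sF$ with the filtration $F^\bullet$ of \S\ref{void-filtration}, defined by the operator $N$ of the factor $W$. A decomposition on $B\times X$ induces decompositions of $E(\sF)$ and $V*\sF$ in which $\res$ and $\gys$ are sums of maps of perverse sheaves. Hence $\res$ and $\gys$ are strict on $M'$, and $F^\bullet$ induces the monodromy filtration on $M'^{\mathrm{mid}}:=\ker(\res)/\im(\gys)$.

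We claim that $\kappa'$ is strict on $M'^{\mathrm{mid}}$. By the localization triangles, $M'^{\mathrm{mid}}$ is the image of
$$
\hh(W*E_!)\to\hh(W*E_*).
$$
Apply Lemma \ref{lem-lowering} to $\sM(\sF)|_{Y^\circ}$ (\emph{cf.}~Remark \ref{rem-other-stacks}). We obtain an operator $N^-$ on $M'^{\mathrm{mid}}$ with $[N^0,N]=2N$, where $N^0:=[N,N^-]$. Both $N$ and $N^-$ commute with $\kappa'$, since they come from morphisms on $Y^\circ$. By Morozov's lemma, $N^0$ is the neutral element of an $\mathfrak{sl}_2$-triple containing $N$. Its eigenspaces split the monodromy filtration and are preserved by $\kappa'$, which proves the claim.

\emph{Step 3: conclusion.} Let $a$ be a $\Pi$-invariant element, of weight $m$ for the $\SL_2$ acting through $W$. Choose a lift $s\in F^mM'$. By (i), the class of $\kappa's$ in $M'^{\mathrm{mid}}$ equals $\kappa'(s-s_1)$. By Step 2, we can thus modify the lift $s\in F^m$ so that $\kappa's=\gys(b)$ with $b\in F^m$.

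By \eqref{eq-graded}, we have $\gr_FM'=W\circ M$. The exact functor $W\circ(-)$ preserves property (2) of Lemma \ref{lem-partial}, so
$$
\pr(b)\equiv(W\circ\partial_V^{\sF})a\quad\text{modulo }F^{m+1}.
$$
Together with (ii), this gives the desired identity modulo $F^{m+1}$. Its three terms preserve the total degree, which on $\Pi$-invariants is the weight $m$. The identity therefore holds exactly.
\end{proof}

\begin{thm}\label{thm-inner}
Let $\psi\in\Hom(\Pi,\cG)$ and let $\mathfrak z_\psi$ be the Lie algebra of $Z_\psi$. There are $Z_\psi$-equivariant linear maps $\xi\mapsto\partial_\xi^{\sF}$ from $\mathfrak z_\psi$ to $\End_{\widetilde{\mathsf C}_\psi}(\sF)$ such that
$$
\partial_\xi^{\sG}\alpha-\alpha\,\partial_\xi^{\sF}=\xi\cdot\alpha
$$
for every morphism $\alpha:\sF\to\sG$ of $\widetilde{\mathsf C}_\psi$. In particular, $[\partial_\xi,\partial_{\xi'}]=\partial_{[\xi,\xi']}$.
\end{thm}

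\begin{proof}
In $\widetilde{\mathsf C}_\psi$, the operator $\partial_V^{\sF}$ becomes a $Z_\psi$-invariant element of $\End(V^\psi)\otimes\End(\sF)$. The operator $\pr\Omega$ becomes the action on $V^\psi\otimes W$ of the component of $\Omega$ in $\mathfrak z_\psi\otimes\mathfrak z_\psi$. This component is nondegenerate, since $\Omega$ is nondegenerate and $\Pi$-invariant. Write it as $\sum_i\xi^i\otimes\xi_i$ for dual bases. As in \eqref{eq-commutator}, Proposition \ref{prop-leibniz} gives
$$
\partial_V^{\sG}\alpha-\alpha\,\partial_V^{\sF}=\sum_i\xi^i|_{V^\psi}\otimes(\xi_i\cdot\alpha).
$$

The group $\psi(\Pi)$ has finite center, so $\mathfrak z_\psi$ acts faithfully on $\mathscr O(\cG/\psi(\Pi))$. It therefore acts faithfully on $V^\psi$ for some $V$. Apply a $Z_\psi$-equivariant retraction $\End(V^\psi)\to\mathfrak z_\psi$ to $\partial_V^{\sF}$, and write the result as $\sum_i\xi^i\otimes\partial_{\xi_i}^{\sF}$.
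\end{proof}

\section{From cusp forms to kernels}\label{sec-kernels}

We now fix $\sigma$ with $\mathbf H_{D,[\sigma]}\neq0$, and an eigenvector $f\in\mathbf H_{D,[\sigma]}$ of the excursion operators. Let $\Gamma$ be the Zariski closure of $\sigma_{\ad}(\pi)$. Its identity component is semisimple by \cite[Corollaire 1.3.9]{Del80}. The goal of this section is to show that $f$ is detected by lisse kernels, and by finitely many of them.

\subsection{Shtukas as a trace}

\begin{void}
The lattice $\Xi$ permutes the components of $\Bun_{G,D}$ freely, and the Hecke functors attached to $\cG$ preserve each component. We replace $B$ by a union of components representing the $\Xi$-orbits, and no longer mention $\Xi$.

A \emph{kernel} is a complex on $B\times B$ twisted by $(-\mathcal G_B)\boxplus\mathcal G_B$. Convolution with $\sS_W$ on the left and on the right defines functors $\Hk^l_W$, $\Hk^r_W$ on kernels, with fibers $V^l*(-)$, $V^r*(-)$ at $y$. These are the Hecke functors for $G\times G$ with the level $(\mu,-\mu)$, whose Satake sheaves on the second factor are obtained from the $\sS_W$ by inverting modifications.

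From now on, we apply \S\S\ref{sec-hecke}--\ref{sec-inner} to $G\times G$. In particular, $\mathsf P$ consists of kernels, and is acted on by $\Rep(\cG\times\cG)$.
\end{void}

\begin{void}
Let $\delta:=\Delta_!\coeff$ be the diagonal kernel. For a kernel $\sK$, put
$$
\fd(\sK):=\Hom(\delta,\sK),\qquad\ft(\sK):=H^0_c(B,(\id,\Fr)^*\sK).
$$
The pullback is untwisted, by the canonical isomorphism $\Fr^*\mathcal G_B\simeq\mathcal G_B$. Both $\Hk^l_W\delta$ and $\Hk^r_W\delta$ are the $!$-direct image of $\sS_W$ from the Hecke stack. By base change, $\ft(W^l*\delta)$ is the stalk at $(y,\ldots,y)$ of the cohomology sheaf of Shtukas $\mathscr H^0_{I,W}$ of \cite[\S8.2]{Zha}.

In particular $f\in\ft(\delta)$, so it defines a natural transformation
$$
f:\fd\to\ft,\qquad\alpha\mapsto\alpha(f).
$$
\end{void}

\begin{void}\label{void-shtuka-input}
We use the following results on Shtukas (\emph{cf.}~\cite[\S\S8.4--8.5]{Zha}).
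\begin{enumerate}
\item The sheaf $\mathscr H^0_{I,W}$ is ind-lisse on $U^I$. This is Xue's theorem \cite[Theorem 4.2.3]{Xue}, whose validity for covers is recorded in \cite[\S8.5]{Zha}.
\item Monodromy and the partial Frobenius operators define an action of $\pi_1(U)^I$ on the Hecke-finite part of its stalk.
\item Let $v\in W$ and $v^\vee\in W^\vee$ be invariant under the diagonal $\cG$. Write $\cre_v(f)\in\ft(W^l*\delta)$ for the image of $f$ under $v$. For $w\in\pi_1(U)^I$, the image of $w\cdot\cre_v(f)$ under $v^\vee$ is $\langle v^\vee,\sigma_{\ad}(w)v\rangle f$.
\end{enumerate}
\end{void}

\subsection{A finiteness statement}

\begin{void}\label{void-bound}
Choose a quasi-compact open substack $B_0\subset B$, defined over $\mathbf F_q$, which contains the support of $f$. Let $\delta_0$ be the $!$-direct image of $\coeff$ along $B_0\to B\times B$. Then $f$ is an element of weight $0$ of $\ft(\delta_0)$. There is an integer $C$ such that, for any perverse $\sF$ and $\alpha:\delta_0\to\sF[j]$,
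\begin{equation}\label{eq-bound}
\alpha(f)\neq0\ \Longrightarrow\ |j|\leq C.
\end{equation}
Indeed, over $B_0\times B_0$, the cohomology sheaves of all perverse sheaves lie in a fixed range of degrees. Thus $\alpha=0$ for $j\ll0$, and $H^j_c(B_0,(\id,\Fr)^*\sF)=0$ for $j\gg0$.
\end{void}

\begin{lem}\label{lem-extension}
Let $\iota:\sK\to\sK'$ be a morphism of kernels over a finite field, such that $\sK$ and the cone of $\iota$ have weights $\leq0$. Assume that $\sK$ is bounded and extended by zero from a quasi-compact open substack.
\begin{enumerate}
\item The map $\ft(\iota)$ is injective on the part of weight $0$.
\item For $\sG\in\mathsf P$ and $\alpha:\sK\to\sG$ over $k$, there is $\alpha':\sK'\to\sG$ such that $\alpha'\iota$ and $\alpha$ agree on the part of weight $0$ of $\ft(\sK)$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $\ft(\iota)$ has weights $\leq-1$, which proves (1). In (2), only finitely many constituents of $\sG$ are involved, so we may assume that $\sG$ is pure of weight $0$ over a finite field. Then $\Hom(\sK,\sG)$ is finite-dimensional of weights $\geq0$, while $\ft(\sG)$ has weights $\leq0$. We may therefore replace $\alpha$ by its component of weight $0$. The obstruction to extending it lies in $\Ext^1(\operatorname{cone}(\iota),\sG)$. This group is a limit, over quasi-compact open substacks, of finite-dimensional spaces of weights $\geq1$. The obstruction thus vanishes.
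\end{proof}

\begin{void}\label{void-pointed}
Let $K$ be a composite of functors $K_{\mathfrak a}$ as in \eqref{eq-eta-ideal} and of functors
\begin{equation}\label{eq-integral}
\sK\mapsto p_!(\Hk_W\sK\otimes L)[2d](d),
\end{equation}
where $L$ is lisse and pure of weight $0$ on $U^d$, and $p$ is the projection along $U^d$. Let $\eta:\id\to K$ be a natural transformation, defined together with $K$ over a finite field. Write $\eta_n:\id\to K^n$ for its iterates.

Denote by $\mathsf P(K)\subset\mathsf P$ the full subcategory on which $\eta$ is split injective. It is stable under summands. The composite of two such transformations $\eta$, $\eta'$ equals both $\eta_{K'}\circ\eta'$ and $K(\eta')\circ\eta$. Hence $\mathsf P(KK')=\mathsf P(K)\cap\mathsf P(K')$.
\end{void}

\begin{prop}\label{prop-finite}
There is a finite set $\Sigma\subset\mathsf P(K)$ of simple perverse sheaves with the following property. For $\sG\in\mathsf P(K)$ and $\alpha\in\fd(\sG)$, the class $\alpha(f)$ is a finite sum of classes $\beta\alpha'(f)$, where
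$$
\delta\xrightarrow{\alpha'}\sF[j]\xrightarrow{\beta}\sG,\qquad\sF\in\Sigma.
$$
If moreover $\eta_n(f)\neq0$ for all $n$, then $f:\fd\to\ft$ is nonzero on $\mathsf P(K)$.
\end{prop}

\begin{proof}
Call a complex over a finite field \emph{split} if it is pure of weight $0$ and a finite sum of shifted perverse sheaves. Hecke functors and projective direct images preserve split complexes. For an open immersion $j$, the maps $j_!\to j_{!*}$ on the summands of a split complex have a split target and a cone of weights $\leq0$.

The diagonal of $B_0$ is affine of finite type, so it factors as an open immersion followed by a projective morphism. The same holds for $U^d\to\operatorname{Spec}k$. We thus find split complexes $\sG_i$ and morphisms
$$
\delta_0\to\sG_0,\qquad K\sG_i\to\sG_{i+1}
$$
with cones of weights $\leq0$. The induced morphism $K^n\delta_0\to\sG_n$ also has a cone of weights $\leq0$. Its composite with $\eta_n$ is
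\begin{equation}\label{eq-chain}
\delta_0\to\sG_0\to\sG_1\to\cdots\to\sG_n,
\end{equation}
where each $\sG_i\to\sG_{i+1}$ factors through $\eta$.

Take $n:=2C+1$, and let $f^{(n)}\in\ft(\sG_n)$ be the image of $f$. Decompose each $\sG_i$ over $k$. Then \eqref{eq-chain} is a finite sum of chains
$$
\delta_0\to\sF_0[j_0]\to\cdots\to\sF_n[j_n],
$$
where the $\sF_i$ are simple and nonzero over $B_0\times B_0$. In a chain which does not kill $f$, we have $-C\leq j_0\leq\cdots\leq j_n\leq C$ by \eqref{eq-bound}. Hence $j_i=j_{i+1}$ for some $i$. The corresponding arrow is an isomorphism and factors through $\eta$, so $\sF_i\in\mathsf P(K)$. Let $\Sigma$ consist of these sheaves. Applying Lemma \ref{lem-extension}(2) to $\delta_0\to\delta$, we see that $f^{(n)}$ is a sum of the required form.

Let $\sG\in\mathsf P(K)$ and $\alpha\in\fd(\sG)$. Since $\eta_n$ splits on $\sG$, the restriction of $\alpha$ to $\delta_0$ factors through $\eta_n:\delta_0\to K^n\delta_0$. By Lemma \ref{lem-extension}(2), $\alpha(f)$ is the image of $f^{(n)}$ under a morphism $\sG_n\to\sG$. This proves the first assertion. If $\eta_n(f)\neq0$, then $f^{(n)}\neq0$ by Lemma \ref{lem-extension}(1), which proves the second.
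\end{proof}

\subsection{Detection by lisse kernels}

\begin{void}\label{void-K}
Choose a faithful $V\in\Rep(\cG)$, of dimension $d$. Let $L$ be the local system on $U_k$ defined by $V$ and $\sigma_{\ad}$. It is semisimple, so by \S\ref{void-weights} it has a model over a finite field which is pure of weight $0$ with trivial determinant. Choose antisymmetric tensors $\epsilon\in V^{\otimes d}$ and $\epsilon^\vee\in(V^\vee)^{\otimes d}$ with $\langle\epsilon^\vee,\epsilon\rangle=1$. They are $\cG$-invariant.

Let $K^l$ be the functor \eqref{eq-integral} formed with $\Hk^l_{V^{\boxtimes d}}$ and $(L^\vee)^{\boxtimes d}$. Define $\eta^l:\id\to K^l$ as $\epsilon\otimes\epsilon^\vee$ followed by the Gysin map of the point $(y,\ldots,y)$. Define $K^r$ in the same way, and put
$$
K:=K^lK^r,\qquad\mathsf L:=\mathsf P(K).
$$
By fusion, $K$ and $\eta$ commute with the action of $\Rep(\cG\times\cG)$, so $\mathsf L$ is stable under it.
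\end{void}

\begin{lem}\label{lem-lisse}
Objects of $\mathsf L$ are lisse.
\end{lem}

\begin{proof}
Let $\sF\in\mathsf L$ be simple and perverse, and let $\Hk$ be either $\Hk^l$ or $\Hk^r$. By adjunction, a retraction of $\eta^l$ or $\eta^r$ gives a morphism
$$
\varphi:\Hk_{V^{\boxtimes d}}\sF\to\sF\boxtimes L^{\boxtimes d}.
$$
Over the diagonal, it induces a map $\Hk_{\bigwedge^dV}\sF\to\sF\boxtimes\bigwedge^dL$. Both sides are $\sF\boxtimes\coeff$, and the map is a nonzero scalar, as one sees at $y$. Averaging over the symmetric group preserves this scalar, so we may assume that $\varphi$ is equivariant.

Fix $y'\in U(k)$, restrict $\varphi$ to $U\times\{y'\}^{d-1}$, and antisymmetrize the last $d-1$ factors. By duality, we obtain a morphism
$$
\varphi_{y'}:\Hk_V\sF\to\sG\boxtimes\bigl(L\otimes\textstyle\bigwedge^{d-1}L_{y'}\bigr),
$$
where $\sG$ is the fiber at $y'$ of $\Hk_{\bigwedge^{d-1}V^\vee}\sF$. Over $y'$, its composite with the projection onto $\bigwedge^dL_{y'}$ is induced by an isomorphism $V\simeq\bigwedge^{d-1}V^\vee$. Thus $\varphi_{y'}$ is split injective over $y'$.

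Consider a simple constituent of $\Hk_V\sF$ which is not the external product of a kernel with a summand of $L$. The morphism $\varphi_{y'}$ kills it on perverse cohomology. Restriction to $y'$ is $t$-exact, up to a shift, on ULA complexes, so this constituent vanishes over $y'$. As $y'$ is arbitrary, there is no such constituent.

The same applies to the constituents of $V^l*\sF$ and $V^r*\sF$, which lie in $\mathsf L$. We conclude by iteration, since every irreducible representation of $\cG$ occurs in a tensor power of $V$.
\end{proof}

\begin{lem}\label{lem-nonzero}
We have $\eta_n(f)\neq0$ for all $n$. Hence $f:\fd\to\ft$ is nonzero on $\mathsf L$.
\end{lem}

\begin{proof}
Put $m:=2nd$. Let $\mathscr H^\bullet$ be the cohomology sheaves of Shtukas with coefficients in $V^{\boxtimes m}$, tensored with $(L^\vee)^{\boxtimes m}$. The sheaf $\mathscr H^j$ has weights $\leq j$. In the Leray spectral sequence, the edge map
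$$
H^{2m}_c(U^m,\mathscr H^0)(m)\to\ft(K^n\delta)
$$
therefore has a kernel of weights $\leq-1$. Its source is the space of geometric coinvariants of the stalk of $\mathscr H^0$ (\emph{cf.}~\S\ref{void-shtuka-input}). The class $\eta_n(f)$ is the image of
$$
c:=\cre_{\epsilon^{\otimes2n}}(f)\otimes(\epsilon^\vee)^{\otimes2n},
$$
which has weight $0$. It suffices to show that $c$ is nonzero in the coinvariants.

Contract the stalk with $(\epsilon^\vee\otimes\epsilon)^{\otimes2n}$, then apply a linear form on $\ft(\delta)$ with value $1$ on $f$. This gives a linear form $\lambda$ which factors through the quotient of weight $0$ of $\mathscr H^0$. Geometric monodromy acts semisimply on that quotient. If $c$ vanished in the coinvariants, the function $\gamma\mapsto\lambda(\gamma c)$ on $\pi^m$ would be a sum of matrix coefficients of nontrivial irreducible representations. However, \S\ref{void-shtuka-input}(3) gives
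$$
\lambda(\gamma c)=\langle(\epsilon^\vee)^{\otimes2n},\sigma_{\ad}(\gamma)\epsilon^{\otimes2n}\rangle\cdot\langle(\epsilon^\vee)^{\otimes2n},\sigma_{\ad}(\gamma)^{-1}\epsilon^{\otimes2n}\rangle.
$$
This is a regular function on $\Gamma^m$. Identify $\coeff$ with $\mathbf C$. On a maximal compact subgroup, the two factors are complex conjugate, and they equal $1$ at the identity. The function thus has nonzero mean, which is a contradiction.

The last assertion follows from Proposition \ref{prop-finite}.
\end{proof}

\section{The Arthur parameter}\label{sec-proof}

In this section, we place the leading term of $f$ in a D-module and complete the proof of Theorem \ref{thmx-arthur}.

\subsection{The leading term}

\begin{void}
Consider the simple perverse $\sF\in\mathsf L$ such that $f$ is nonzero on some shift of $\sF$. They exist by Lemma \ref{lem-nonzero}. Let $O\subset\cg\times\cg$ be maximal among their orbits, and let $\mathfrak p$, $\mathfrak q$ be as in \S\ref{void-quotient}. We restrict $\fd$ and $\ft$ to
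$$
\mathsf L\cap\mathsf P_{\geq O}=\mathsf P(KK_{\mathfrak q}),
$$
and denote by $\Sigma$ the finite set attached to $KK_{\mathfrak q}$ by Proposition \ref{prop-finite}.
\end{void}

\begin{void}\label{void-leading}
Every class $\alpha(f)$ is killed by $\mathfrak p^{2C+1}$. To see this, expand the iterates of $\eta_{\mathfrak p}$ into chains, as in the proof of Proposition \ref{prop-finite}. A chain passing through an orbit $>O$ kills $f$, by maximality. Along any other nonzero chain, the shifts strictly increase, because $\hh(\eta_{\mathfrak p})=0$. We conclude by \eqref{eq-bound}.

Write $\ft[\mathfrak p^n]\subset\ft$ for the subfunctor killed by $\mathfrak p^n$, and let $n$ be minimal such that it contains the image of $f$. We obtain a nonzero natural transformation
$$
\fd/\mathfrak p\fd\to\ft[\mathfrak p^n]/\ft[\mathfrak p^{n-1}]
$$
between functors which are defined on the image of $\mathsf L\cap\mathsf P_{\geq O}$ in $\mathsf P_O$. Put $\mathsf C:=\mathsf L\cap\mathsf C_O$. Evaluating on $\sF[j]$ for $\sF\in\mathsf C$, we get functors $\fd^j$, $\ft^j$ on $\mathsf C$ and natural transformations $f_j:\fd^j\to\ft^j$.

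We fix the \emph{least} $j$ with $f_j\neq0$.
\end{void}

\begin{lem}\label{lem-support}
The map $f_j$ vanishes on every $\sG\in\mathsf C$ which has no constituent in $\Sigma$.
\end{lem}

\begin{proof}
For $\sF\in\Sigma$, a nonzero morphism $\sF[j']\to\sG[j]$ has $j'<j$. The assertion follows from Proposition \ref{prop-finite} and the choices of $O$ and $j$.
\end{proof}

\begin{void}
By Lemma \ref{lem-lisse}, \S\ref{void-blocks} applies to $\mathsf C$. Choose $\psi=(\psi^l,\psi^r):\Pi\to\cG\times\cG$ such that $f_j$ is nonzero on its block. De-equivariantize $\fd^i$ and $\ft^i$, and take fibers at $\psi$. Then $f_j$ becomes a nonzero $Z_\psi$-equivariant element of
$$
\mathbf M:=\Hom_{\widetilde{\mathsf C}_\psi}(\widetilde\fd^j_\psi,\widetilde\ft^j_\psi).
$$
Write $\rho:\pi\to\cG$ and $\phi:\SL_2\to\cG$ for the two components of $\psi^l$. Write $Z\subset\cG$ for their centralizer, with Lie algebra $\mathfrak z$.
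\end{void}

\subsection{Weil structures}

\begin{void}\label{void-cyclic}
For $x\in U(k)$, there are isomorphisms
\begin{equation}\label{eq-cyclic}
\Hk^l_{V,x}\delta\simeq\Hk^r_{V,x}\delta,\qquad\ft(\Hk^l_{V,x}\sK)\simeq\ft(\Hk^r_{V,\Fr x}\sK).
\end{equation}
The second one is induced by the map $(P^0\sim P^1)\mapsto(P^1,\ \Fr P^0\sim\Fr P^1)$. This map is the relative Frobenius of $p_1$, hence a universal homeomorphism. When $\sK$ is a Hecke transform of $\delta$, the two isomorphisms compose to the partial Frobenius operator of \cite[\S8.4]{Zha}.

Both isomorphisms are natural in $V$ and compatible with tensor products. They are defined in families over $U$, so on lisse kernels they are compatible with parallel transport. The first preserves the determinant line bundle of the modification, and the second pulls it back to its $q$th power.
\end{void}

\begin{void}
Choose a path from $\Fr y$ to $y$. Combined with it, a partial Frobenius operator is the action of an element $w_0\in\Weil$ of degree $\pm1$.

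By Tannaka duality, the isomorphisms \eqref{eq-cyclic} make each of $\widetilde\fd$ and $\widetilde\ft$ a module over $\mathscr O(\cG)$. We denote the corresponding universal points of $\cG$ by $\mathbf a$ and $\mathbf b$, and view them as isomorphisms $V^l\to V^r$. These module structures are equivariant for the two-sided action of $\cG\times\cG$ on $\cG$. They commute with all morphisms of the de-equivariantized category, and in particular with $\mathfrak p$. They therefore pass to $\bigoplus_i\widetilde\fd^i_\psi$ and $\bigoplus_i\widetilde\ft^i_\psi$.

By \S\ref{void-cyclic}, $\mathbf a$ and $\mathbf b$ intertwine the left and right monodromies, the latter up to conjugation by $w_0$. They also carry the left operator $N$ to nonzero multiples of the right one, with ratio prescribed by the Tate twist of $\kappa$. Hence $g:=\mathbf a^{-1}\mathbf b$ satisfies
\begin{equation}\label{eq-weil-structure}
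g\rho(\gamma)g^{-1}=\rho(w_0\gamma w_0^{-1}),\qquad\operatorname{Ad}_g(N)=q^{\deg w_0}N,
\end{equation}
where $N\in\cg$ is now the raising operator of $\phi$. Any $g$ satisfying \eqref{eq-weil-structure} extends $\rho$ to a homomorphism $\sigma_g:\Weil\to\cG$ with $\sigma_g(w_0)=g$.
\end{void}

\begin{void}\label{void-diagonal-part}
The isomorphisms \eqref{eq-cyclic} preserve cohomological degrees. By \eqref{eq-splitting}, a matrix entry of $\mathbf a$ or $\mathbf b$ from the $\SL_2$-weight $m$ to the weight $m'$ therefore lowers the index $i$ by $m'-m$. The entries with $m'<m$ vanish, since $\mathbf a$ and $\mathbf b$ respect the monodromy filtrations of $N$.

The block diagonal parts $\mathbf a_0$, $\mathbf b_0$ are then again points of $\cG$. They satisfy the same relations, respect the weight gradings, and act on $\widetilde\fd^j_\psi$, respectively $\widetilde\ft^j_\psi$. Through $\mathbf a_0^{-1}\mathbf b_0$, the space $\mathbf M$ is a module over $\mathscr O(\mathcal Y)$, where
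$$
\mathcal Y:=\{g\in\cG\text{ satisfying \eqref{eq-weil-structure} and centralizing }\phi(\mathbb G_m)\}.
$$
This is a coset of $Z$, nonempty because $\mathbf M\neq0$. The \emph{support} of $f_j$ will mean the closed subset of $\mathcal Y$ defined by its annihilator.
\end{void}

\begin{lem}\label{lem-excursion}
Let $g$ lie in the support of $f_j$. Then the semisimplification of $\sigma_g$ is conjugate to $\sigma_{\ad}|_{\Weil}$. Under assumption (2) of Theorem \ref{thmx-arthur}, $\sigma_g$ is semisimple.
\end{lem}

\begin{proof}
Let $W\in\Rep(\cG^I)$. A class $c\in\ft(W^l*\delta)$ defines the natural transformation $\alpha\mapsto(W^l*\alpha)(c)$, hence an element $\Phi(c)\in W\otimes\Hom(\widetilde\fd,\widetilde\ft)$. For lisse $\sG$, the map $\ft(W^l*\alpha)$ is the stalk of a map of ind-lisse sheaves on $U^I$. Thus $\Phi$ is equivariant for $\pi^I$. By the description of the partial Frobenius in \S\ref{void-cyclic} and the naturality of \eqref{eq-cyclic} in $\sK$, we have $\mathbf b\cdot\Phi(c)=\mathbf a\cdot\Phi(w_0c)$ in each leg. Therefore
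$$
\Phi(w\cdot\cre_v(f))=\sigma_{\mathbf a^{-1}\mathbf b}(w)v\cdot f,\qquad w\in\Weil^I.
$$

Pass to the subquotients of \S\ref{void-leading}, and take the component from $\widetilde\fd^j_\psi$ to $\widetilde\ft^j_\psi$. Since $\mathbf a$ and $\mathbf b$ never raise the index, this replaces them by $\mathbf a_0$, $\mathbf b_0$, and $f$ by $f_j$. Now evaluate at $g$. We obtain a linear map from the span of the classes $w\cdot\cre_v(f)$ to $W$, which sends $w\cdot\cre_v(f)$ to $\sigma_g(w)v$ and is compatible with contraction by invariant linear forms $v^\vee$.

By \S\ref{void-shtuka-input}(3), it follows that $\langle v^\vee,\sigma_g(w)v\rangle=\langle v^\vee,\sigma_{\ad}(w)v\rangle$ for all $I,W,v,v^\vee,w$. These functions determine the semisimplification up to conjugacy (\emph{cf.}~\cite[Proposition 11.7]{VLaf}).

Finally, take $W=V\boxtimes V^\vee$, $v=\id_V$, and $w\in\Weil\times1$. Under assumption (2), the algebra spanned by $\sigma_g(\Weil)$ in $\End(V)$ is a quotient of a semisimple $\Weil$-module. It is thus a semisimple algebra, so $\sigma_g$ is semisimple.
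\end{proof}

\subsection{The characteristic variety}

\begin{lem}\label{lem-D-module}
The $\mathscr O(\mathcal Y)$-module structure on $\mathbf M$ extends to a D-module structure. Let $\Cas$ be the Casimir operator of $\mathfrak z$ for the form of Lemma \ref{lem-casimir}, viewed as a differential operator on $\mathcal Y$. Then $f_j$ is killed by a nonzero polynomial in $\Cas$.
\end{lem}

\begin{proof}
For $\xi\in\mathfrak z$, put $\nabla_\xi:=\xi-\partial_\xi$, acting on $\widetilde\ft^j_\psi$. Here $\xi$ acts through the $Z_\psi$-equivariance, and $\partial_\xi$ is given by Theorem \ref{thm-inner}. By that theorem, $\nabla$ is an action of $\mathfrak z$ which commutes with all morphisms of $\widetilde{\mathsf C}_\psi$. It therefore acts on $\mathbf M$ by composition.

Functions of $\mathbf b_0$ commute with $\partial_\xi$, so $\nabla_\xi$ differentiates them along the translation by $\xi$. On $\mathbf M$, it commutes with functions of $\mathbf a_0$. Since $Z$ acts simply transitively on $\mathcal Y$ by translation, we obtain a D-module structure.

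On a $Z_\psi$-invariant vector of $\widetilde\ft^j_\psi(\sF)$, the operator $\nabla_\xi\nabla_{\xi'}$ agrees with $\partial_{\xi'}\partial_\xi$. Hence $\Cas$ acts there through the Casimir expression in the $\partial_\xi^{\sF}$. The latter is a natural endomorphism of the objects of the block, so it is a scalar on each simple one. Let $P$ be a nonzero polynomial vanishing at the scalars of the objects of $\Sigma$ in the block. By Lemma \ref{lem-support}, $P(\Cas)f_j$ kills the invariant vectors of $\widetilde\fd^j_\psi(\sF)$ for every $\sF$. It is $Z_\psi$-equivariant, so it is zero.
\end{proof}

\begin{prop}\label{prop-distinguished}
There is a point $g$ in the support of $f_j$ whose centralizer in $Z$ contains no nontrivial torus.
\end{prop}

\begin{proof}
By Lemma \ref{lem-excursion}, the semisimple parts of all points of the support are conjugate in $\cG$. The support thus lies in finitely many conjugacy classes of $\cG$. Choose a smooth point $g$ near which it lies in a single class.

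Identify the cotangent spaces of $\mathcal Y$ with $\mathfrak z$, using translation and the form of Lemma \ref{lem-casimir}. The tangent space of the conjugacy class of $g$ is orthogonal to the centralizer of $g$ in $\cg$. Hence the conormal space of the support at $g$ contains $\mathfrak z^g$.

The D-module generated by $f_j$ is coherent and has the same support as $f_j$. By Kashiwara's equivalence, its characteristic variety contains the conormal bundle of the smooth locus of this support. By Lemma \ref{lem-D-module}, the symbol of $\Cas$ vanishes on the characteristic variety. The quadratic form therefore vanishes on $\mathfrak z^g$. By Lemma \ref{lem-casimir}, $\mathfrak z^g$ contains no nonzero cocharacter.
\end{proof}

\begin{void}
We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thmx-arthur}]
Take $g$ as in Proposition \ref{prop-distinguished}. By definition of $\mathcal Y$, the map $\tau(w):=\sigma_g(w)\phi(d_w)^{-1}$ is a homomorphism which commutes with $\phi$. Let $\Theta$ be the Zariski closure of its image. It contains the reductive normal subgroup $\psi^l(\Gamma)$, with commutative quotient. The unipotent radical $\Theta_u$ meets $\psi^l(\Gamma)$ trivially, so it is central. Hence $\Theta=\Theta_r\times\Theta_u$ with $\Theta_r$ reductive, and
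$$
\sigma_g(w)=\tau_0(w)\,\phi(d_w)\,u^{\deg w},
$$
where $\tau_0$ has dense image in $\Theta_r$ and $u\in\Theta_u$.

Let $S$ be the centralizer of $\tau_0$ and $\phi$ in $\cG$. It is reductive, and $u\in S^\circ$. The homomorphism $\tau_0(w)\phi(d_w)$ is semisimple and is a limit of $S$-conjugates of $\sigma_g$. By Lemma \ref{lem-excursion}, we may conjugate so that it equals $\sigma_{\ad}$ on $\Weil$.

The centralizer of $u$ in $S$ is the centralizer of $g$ in $Z$, so it contains no nontrivial torus. It contains the center of $S^\circ$. Therefore $S^\circ$ is semisimple.

Next, let $A$ be the connected center of $\Theta_r^\circ$. Its commutators with $\Theta_r$ lie in the finite group $A\cap\psi^l(\Gamma)$, so they are trivial. Thus $A$ is a central torus of $S$, and $A=1$. Every character of $\Theta_r$ then has finite order, so $\tau_0$ is pure of weight $0$ (\emph{cf.}~\S\ref{void-weights}).

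The homomorphism $\phi$ lifts uniquely to $H$. Put $\sigma_0(w):=\sigma(w)\phi(d_w)^{-1}$. It commutes with $\phi$, by uniqueness of the lift, and $\sigma_{0,\ad}$ restricts to $\tau_0$. Hence $(\sigma_0,\phi)$ is an Arthur parameter for $\sigma$, with centralizer $S$.

Under assumption (1), $S^\circ$ centralizes a regular semisimple element, so it lies in a torus. Being semisimple, it is trivial. Under assumption (2), $\sigma_g$ is semisimple by Lemma \ref{lem-excursion}, so $u=1$. Then the reductive group $S$ contains no nontrivial torus, so it is finite.
\end{proof}
\end{void}

\begin{rem}
Lemma \ref{lem-D-module} alone cannot give $u=1$. The D-modules of cuspidal character sheaves are supported on distinguished conjugacy classes, and the Casimir operator acts on them locally finitely. Proving the full conjecture along these lines requires excluding such modules from $\mathbf M$, which we have not done.
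\end{rem}

\appendix

\section{Related works}

\subsection{Arthur parameters}

\begin{void}
A filtration of automorphic functions by nilpotent orbits is introduced in \cite{GLR1}. In \cite{GLR2}, its graded pieces are computed on the spectral side, in the unramified untwisted case, and ellipticity follows from their torsion-freeness. Lemma \ref{lem-D-module} is our automorphic substitute for that statement. In the setting of \cite{GLR2}, their conclusion is stronger than ours.

The existence of an Arthur parameter in Theorem \ref{thmx-arthur} is due to \cite{OA1,OA2} when $G$ is semisimple and the cover is trivial.
\end{void}

\subsection{Sources of the method}

\begin{void}
The interpretation of the determinant class as an element of the dual Lie algebra goes back to Ginzburg \cite{Gin}, and in its equivariant form to Bezrukavnikov and Finkelberg \cite{BF}. That Arthur's $\SL_2$ should be a Lefschetz $\SL_2$ is part of Arthur's conjectures \cite{Art}. The truncation in \S\ref{sec-sl2} is modelled on Lusztig's theory of cells \cite{Lus}. Commutator relations obtained by letting two modifications collide, akin to Lemma \ref{lem-casimir}, appear in work of Liu and Wang on derivatives of $L$-functions (\emph{cf.}~\cite{Liu,WW}).

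The functors $K^n$ of \S\ref{void-K} are finite substitutes for Beilinson's spectral projector (\emph{cf.}~\cite{AGKRRV}). The passage from the cohomology of Shtukas to a module over a variety of parameters is Drinfeld's construction, as presented in \cite{LZ}.
\end{void}

\end{document}
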